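\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\ind{\operatorname{ind}}
\def\Td{\operatorname{Td}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\End{\operatorname{End}}
\def\ch{\operatorname{ch}}
\def\cs{\operatorname{cs}}
\def\res{\operatorname{res}}
\def\CC{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\an{\varphi_{\rm an}}
\def\tp{\varphi_{\rm top}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Index of elliptic operators\\ for an arbitrary group of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Fredholm index of elliptic operators with shifts for every
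smooth action of every discrete group on a closed manifold. The symbol is an
invertible matrix over the algebraic crossed product. The index is a finite sum
of explicit integrals over the fixed point sets of elements of finite order.
Elements of infinite order contribute nothing, whatever their fixed points are.
We also show that the formula becomes false if the symbol is only required to
be invertible in the $C^*$-crossed product.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let a discrete group $\Gamma$ act smoothly on a closed manifold $M$ of dimension
$n\ge1$. This paper is about the index of operators
\begin{equation}\label{op}
 D=\sum_{h\in\Gamma}D_hT_h:\ C^\infty(M,\CC^N)\longrightarrow C^\infty(M,\CC^N),
 \qquad T_hu=u\circ h^{-1},
\end{equation}
where the $D_h$ are pseudodifferential operators ($\psi$DO) of order zero, only
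finitely many of them nonzero. The symbol $\sigma(D)$ is a matrix over the
algebraic crossed product $C^\infty(S^*M)\rtimes\Gamma$, and $D$ is elliptic if
this matrix is invertible.

Index formulas were found for finite groups by Antonevich \cite{Ant} and for a
class of isometric actions by Nazaikinskii, Savin and Sternin \cite{NSS}. Savin
and Sternin \cite{SS} treated an arbitrary action of $\mathbb Z$, and Abbas and
Savin \cite{AbS} treated $\mathbb Z\times F$ with $F$ finite. For a general group
the index splits into terms $\ind_gD$, one for each conjugacy class $[g]$. The
term of the unit was computed by Perrot and Rodsphon \cite{PR,Per}; see
\cite{GKN} for the counterpart in deformation quantization. At nondegenerate
fixed points Perrot has residue formulas involving complete symbols (see
\cite{Per}). Savin and Schrohe \cite{SSch} identified the terms of finite order
with algebraic indices, again defined by complete symbols, and proved that the
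other terms vanish for a class of groups containing the finite extensions of
Abelian groups. As far as we know, no formula for the whole index in terms of
the principal symbol was available for general $\Gamma$.

Our main result is such a formula, with \emph{no assumption on the group or on
the action}:
\begin{equation}\label{main0}
 \ind D=\sum_{[g]\text{ of finite order}}
 \langle[\sigma(D)],{\rm Todd}_g(T^*_\CC M)\rangle .
\end{equation}
Here ${\rm Todd}_g$ is an explicit cyclic cocycle supported on the fixed points
of the elements of $[g]$. In fact we compute every term $\ind_gD$. For a
torsion-free group only the unit remains, so the formula of \cite{SS} holds for
all such groups. The ellipticity hypothesis cannot be relaxed to invertibility
in a $C^*$-crossed product (Proposition~\ref{counter}).

The proof in \cite{SS} passes to the mapping torus of the diffeomorphism. We
use instead all flat bundles with fibre $M$ over closed manifolds. We show that
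in cyclic homology the character of any elliptic symbol is a linear combination
of characters of families of ordinary elliptic operators on these bundles. The
Atiyah--Singer theorem for families then applies. Testing cyclic cocycles on
geometric cycles in this way goes back to Baum and Connes \cite{BC}. The
geometric input is that cycles of high dimension with short edges are
boundaries. This principle, and the count of volumes behind it, come from the
recent proof of the Bass trace conjecture by OpenAI \cite{OA}. The vanishing of
$\ind_gD$ for $g$ of infinite order is an adaptation of that work, and it can
also be deduced from \cite{OA1}. For elements of finite order we need the
principle with nontrivial coefficients. We therefore prove a version at the
level of chains, by a different argument based on random partitions and the
Lov\'asz local lemma. No result of \cite{OA,OA1} is assumed.

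Sections 1--3 introduce the localized indices, the Chern characters and the
virtual bundle that stands for the Todd class. The index theorem is stated in
Section 4. Section 5 contains the result on short simplices. Section 6 applies
it to elements of infinite order, and Section 7 to elements of finite order.
Section 8 gives the form \eqref{main0} of the theorem. The last section contains
an example and the counterexample just mentioned.

\section{Ellipticity and localized indices}

Put $X=S^*M$ and $\cA=C^\infty(X)\rtimes\Gamma$. Let $\Psi^j$ be the algebraic
crossed product of the classical $\psi$DOs of order $j$ by $\Gamma$. The action
need not be faithful, so we regard \eqref{op} as a matrix over $\Psi^0$. Matrix
sizes are suppressed, and all traces include the matrix trace.

\begin{definition}
The operator $D$ is \emph{elliptic} if $\sigma=\sigma(D)=\sum\sigma(D_h)T_h$ is
an invertible matrix over $\cA$.
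\end{definition}

Lifting $\sigma^{-1}$ and summing $n+1$ terms of the Neumann series, we find $R$
over $\Psi^0$ such that $S_0=1-RD$ and $S_1=1-DR$ are over $\Psi^{-n-1}$. So $D$
is Fredholm on $L^2$. Let $e_0={\rm diag}(1,0)$, $e_1={\rm diag}(0,1)$ and
\begin{equation}\label{idem}
 V=\begin{pmatrix}S_0&-(1+S_0)R\\ D&S_1\end{pmatrix},\quad
 V^{-1}=\begin{pmatrix}S_0&(1+S_0)R\\ -D&S_1\end{pmatrix},\quad
 e=Ve_0V^{-1}.
\end{equation}
Then $e-e_1$ has order $-n-1$ and diagonal entries $S_0^2$ and $-S_1^2$. For
$g\in\Gamma$ put
\[
 \Tr_g\Bigl(\sum A_hT_h\Bigr)=\sum_{h\in[g]}\Tr(A_hT_h),\qquad
 \ind_gD=\Tr_g(e-e_1).
\]
The functional $\Tr_g$ vanishes on $[\Psi^i,\Psi^j]$ when $i+j<-n$. Since
$\ind D=\Tr S_0^2-\Tr S_1^2$, we have a finite sum
\begin{equation}\label{sum}
 \ind D=\sum_{[g]}\ind_gD .
\end{equation}

\section{Chern characters localized at fixed points}

The following construction is the twisted Chern character of \cite{Gor,SS},
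localized at a conjugacy class.

\paragraph{Graded trace.}
Let $E$ be a $\Gamma$-bundle over $X$ with a connection $\nabla$, not assumed
invariant. Since $T_h\nabla T_h^{-1}-\nabla$ is a one-form, $[\nabla,\cdot]$ is a
derivation of $\Omega_E=\Lambda(X,\End E)\rtimes\Gamma$.

Let $g$ have finite order. For $h\in[g]$ the fixed point set $X^h=S^*M^h$ is a
closed manifold, whose components have odd dimensions at most $2n-1$. We orient
$T^*M^h$ by the top power of $\sum d\xi_j\wedge dx_j$, and $X^h$ as the boundary
of the ball bundle. These orientations are respected by $\Gamma$. Let $h_E$ be
the action of $h$ on the fibres of $E$ over $X^h$, and set
\[
 \tau_g\Bigl(\sum a_hT_h\Bigr)=\sum_{h\in[g]}\int_{X^h}\tr(a_hh_E).
\]
The change of variables $h:X^{h'h}\to X^{hh'}$ shows that $\tau_g$ is a graded
trace on $\Omega_E$. On $X^h$ the operator $a_hT_h$ is multiplication by
$a_hh_E$, so Stokes' theorem gives $\tau_g([\nabla,a])=0$.

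\paragraph{Chern--Simons forms.}
A noncommutative connection is a sum $\nabla+a$ with $a\in\Omega^1_E$. For two
of them put $\nabla_t=(1-t)\nabla_0+t\nabla_1$ and
\begin{equation}\label{cs}
 \cs_g(\nabla_0,\nabla_1)=-\frac1{2\pi i}\int_0^1
 \tau_g\Bigl((\nabla_1-\nabla_0)\exp\frac{-\nabla_t^2}{2\pi i}\Bigr)dt .
\end{equation}
We also use connections over $B\times X$, where $B$ is a manifold of parameters.
Then \eqref{cs} is a form on $B$. The usual Chern--Weil computations use only the
two properties of $\tau_g$ above, and give
\begin{gather}
 d_B\cs_g(\nabla_0,\nabla_1)=\tau_g\Bigl(\exp\frac{-\nabla_1^2}{2\pi i}
 -\exp\frac{-\nabla_0^2}{2\pi i}\Bigr),\label{cs1}\\
 \cs_g(\nabla_0,\nabla_1)+\cs_g(\nabla_1,\nabla_2)\equiv\cs_g(\nabla_0,\nabla_2)
 \quad\text{modulo exact forms}.\label{cs2}
\end{gather}
Moreover, \eqref{cs} is invariant under simultaneous conjugation. Hence for
invertible $u$ the form $\cs_g(\nabla_0,u^{-1}\nabla_0u)$ is closed, and its class
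does not depend on $\nabla_0$.

\begin{definition}
For an elliptic symbol $\sigma$ put $\alpha=\sigma^{-1}[\nabla,\sigma]$ and
\begin{multline}\label{Ig}
 I_g(\sigma,E)=\cs_g(\nabla,\sigma^{-1}\nabla\sigma)\\
 =-\frac1{2\pi i}\int_0^1\tau_g\Bigl(\alpha\exp
 \frac{-(\nabla^2+t[\nabla,\alpha]+t^2\alpha^2)}{2\pi i}\Bigr)dt .
\end{multline}
We extend $I_g$ linearly to complex linear combinations of $\Gamma$-bundles.
\end{definition}

At most $2n-1$ factors $\alpha$ occur in a nonzero term. So $I_g(\sigma,E)=0$
outside a finite set of classes that depends only on $\sigma$.

\section{The equation $\ch_gy=\Td_gx$}

For $g\in\Gamma$ we denote by $Z$ the cyclic group generated by $g$, by $C$ the
centralizer of $g$, and put $\bar C=C/Z$. In this section $g^r=1$.

Let $P\to B$ be a principal $C$-bundle over a closed manifold. The quotients
$M_P=(M\times P)/C$ and $X_P=(X\times P)/C$ are flat bundles over $B$, and $Z$
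acts on their fibres. Let $\mathcal T$ be the complexified vertical cotangent
bundle of $M_P$. Over $M_P^g$ a $Z$-bundle $E$ splits into eigenbundles $E_\zeta$
of $g$. As usual, we set
\[
 \ch_gE=\sum_\zeta\zeta\ch E_\zeta,\qquad
 \Td_g\mathcal T=\frac{\Td\mathcal T_1}
 {\ch_g\lambda_{-1}\bigl(\bigoplus_{\zeta\ne1}\mathcal T_\zeta\bigr)} .
\]
Choose by Hermite interpolation a polynomial $f$ such that
\begin{align*}
 f(z)&=\frac{\ln z}{1-z^{-1}}+O\bigl((z-1)^{n+1}\bigr)&&\text{near }z=1,\\
 f(z)&=\frac1{1-z^{-1}}+O\bigl((z-\zeta)^{n+1}\bigr)
 &&\text{near each }\zeta\ne1\text{ with }\zeta^r=1 .
\end{align*}
Write $f(z_1)\cdots f(z_n)$ as a polynomial in the elementary symmetric
functions. For a bundle $E$ of rank $n$, substitute
$\Lambda^1E,\dots,\Lambda^nE$ for these functions. The result is a linear
combination $\psi_r(E)$ of tensor bundles of $E$. For $r=1$ this is a truncation
of the operation $\psi$ of \cite{SS}.

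\begin{lemma}\label{todd}
For every $P$ one has $\ch_g\psi_r(\mathcal T)=\Td_g\mathcal T$ in
$H^*(M_P^g;\CC)$.
\end{lemma}

\begin{proof}
Let $x_j$ be the Chern roots of the eigenbundles and $\zeta_j$ the corresponding
eigenvalues. The left-hand side is $\prod f(\zeta_je^{x_j})$. The bundle
$\bigoplus_{\zeta\ne1}\mathcal T_\zeta$ is equivariantly self-dual, so the
right-hand side is
\[
 \prod_{\zeta_j=1}\frac{x_j}{1-e^{-x_j}}
 \prod_{\zeta_j\ne1}\frac1{1-\zeta_j^{-1}e^{-x_j}} .
\]
The difference consists of terms of degree greater than $n$ in the $x_j$. These
vanish by Bott's argument. Namely, each $\mathcal T_\zeta$ is flat along the
horizontal foliation of $M_P^g$, which has codimension at most $n$. Extend this
partial connection to a connection. Its curvature lies in the ideal of forms
vanishing on the leaves, and the $(n+1)$st power of this ideal is zero.
\end{proof}

\section{Index theorem}

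Bundles over $M$ are pulled back to $X$ without change of notation.

\begin{theorem}\label{main}
Let a discrete group $\Gamma$ act smoothly on a closed manifold $M$, and let $D$
be an elliptic operator \eqref{op}.
\begin{enumerate}
\item[\rm(a)] If $g$ has infinite order, then $\ind_gD=0$.
\item[\rm(b)] If $g^r=1$, then
$\ind_gD=I_g\bigl(\sigma(D),\psi_r(T^*_\CC M)\bigr)$.
\end{enumerate}
Consequently, with $r(g)$ denoting the order of $g$,
\begin{equation}\label{formula}
 \ind D=\sum_{[g]:\ r(g)<\infty}
 I_g\bigl(\sigma(D),\psi_{r(g)}(T^*_\CC M)\bigr),
\end{equation}
and the sum has finitely many nonzero terms.
\end{theorem}

Formula \eqref{formula} follows from (a), (b) and \eqref{sum}. We may replace
$\Gamma$ by the subgroup generated by the supports of $D$ and $R$. Indeed, both
sides of (a) and (b) are sums over the conjugacy classes of this subgroup that
lie in $[g]$. \emph{Throughout the proof $\Gamma$ is therefore finitely
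generated.} The plan is as follows.
\begin{enumerate}
\item We construct a chain map that annihilates all simplices of high dimension
with short edges (Section 5).
\item We convert cyclic chains into simplicial ones. This gives (a) (Section 6).
\item We write the two sides of (b) as values of two cyclic cocycles on one
cycle. The cocycles agree on cycles coming from families of $\psi$DOs, and our
cycle is homologous to a combination of those (Section 7).
\end{enumerate}

\section{Short simplices}

Let $Y$ be the vertex set of a connected graph with all degrees less than $q$.
Let $\ell$ be the graph metric and $G$ a group of automorphisms. Denote by
$\cK_p=\Lambda^{p+1}\CC[Y]$ the oriented $p$-chains of the full simplex on $Y$,
with boundary $\partial$ and augmentation $\varepsilon:\cK\to\CC$.

Fix an integer $\kappa\ge1$. A simplex of dimension $p$ is \emph{$m$-short} if
$m/2\le p\le m$ and its vertices can be ordered as $y_0,\dots,y_p$ with
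$\sum_j\ell(y_{j-1},y_j)\le\kappa m$.

\begin{proposition}\label{short}
For every $m\ge m_0(q,\kappa)$ there is a $G$-equivariant chain map
$F:\cK\to\cK$ with $\varepsilon F=\varepsilon$ that vanishes on all $m$-short
simplices.
\end{proposition}

The proof uses partitions with randomly shifted distances, as in \cite{MPX},
and the following theorem of Moser and Tardos \cite{MT}. \emph{Consider finitely
many events determined by finitely many independent random variables. Suppose
that each event shares variables with at most $\Delta\ge1$ others and has
probability at most $1/(e(\Delta+1))$. As long as some event occurs, select an
occurring event by any rule and resample its variables. Then each event is
selected at most $1/\Delta$ times in expectation.}

\begin{proof}
1. \emph{Bad events.} Let $\xi_v$, $v\in Y$, be independent, with distribution
function $\exp(-e^{-\lambda t})$. We choose $\lambda>0$ below. A point $x$ of a
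simplex is a probability vector $(x_y)$. Put
\[
 \ell_v(x)=\sum_yx_y\ell(v,y),\qquad f_v(x)=\xi_v-\ell_v(x).
\]
For an $m$-short $p$-simplex $s$, let $O_s$ be the set of vertices within
distance $(\kappa+3)m$ of some vertex of $s$. For $0\le\delta\le1$ consider the
following events.
\begin{itemize}
\item $A_v$: $|\xi_v|>m$.
\item $A_s^\delta$: at some $x\in s$, at least $p+1$ of the numbers $f_v(x)$,
$v\in O_s$, are within $\delta$ of the largest of them.
\end{itemize}
A short simplex with given $y_0$ is obtained by marking positions on a walk of
length at most $\kappa m$. There are at most $2(2q)^{\kappa m}$ possibilities.
Each event involves a set of vertices of diameter at most $(3\kappa+6)m$, and
balls of radius $a$ have at most $q^a$ vertices. So each event shares variables
with at most $\Delta=\lfloor e^{cm}\rfloor$ others, where $c=c(q,\kappa)$. Set
$\lambda=c+1$. Then ${\bf P}(A_v)\le2e^{-(c+1)m}$.

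2. \emph{The probability of $A_s^\delta$.} If $A_s^0$ occurs, there are a set
$I\subset O_s$ of size $p+1$ and a point $(x,t)\in s\times\mathbb R$ such that
$\xi_v=t+\ell_v(x)$ for $v\in I$ and $\xi_v\le t+\ell_v(x)$ for
$v\in O_s\setminus I$. Parametrize $s$ by $x=y_0+\sum a_j(y_j-y_{j-1})$ with
$1\ge a_1\ge\dots\ge a_p\ge0$. This domain has volume $1/p!$.

The map $(x,t)\mapsto(t+\ell_v(x))_{v\in I}$ is affine. One column of its matrix
consists of ones, and the entries of the column of $a_j$ are bounded by
$\ell(y_{j-1},y_j)$. By Hadamard's inequality and the inequality of means, its
Jacobian is at most
\[
 J=(p+1)^{(p+1)/2}(2\kappa)^p
\]
in absolute value. Sets $I$ with zero Jacobian contribute probability zero. Put
$b_v=e^{-\lambda(t+\ell_v(x))}$ and $S=\sum_{v\in O_s}b_v$. At $t+\ell_v(x)$ the
distribution function is $e^{-b_v}$ and the density is $\lambda b_ve^{-b_v}$.
Change variables and sum over $I$. Using
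$\sum_I\prod_{v\in I}b_v\le S^{p+1}/(p+1)!$ and $\partial_tS=-\lambda S$, we get
\[
 {\bf P}(A_s^0)\le J\lambda^{p+1}\int_s\int_{\mathbb R}
 \frac{S^{p+1}e^{-S}}{(p+1)!}\,dt\,dx
 \le\frac{J\lambda^p}{p!}\le e^{-(m\ln m)/4+O(m)} .
\]
By compactness of $s$, the events $A_s^\delta$ decrease to $A_s^0$ as
$\delta\downarrow0$. Their probabilities depend only on the matrix
$(\ell(v,y))_{v\in O_s,\,y\in s}$, and for fixed $m$ there are finitely many such
matrices. Hence for large $m$ there is a single $\delta>0$ for which all the
events $A_v$ and $A_s^\delta$ have probability less than $1/(e(\Delta+1))$.

3. \emph{Avoiding the bad events invariantly.} We resample in rounds. In each
round give the events new independent uniform priorities. Resample every
occurring event that has the least priority among the occurring events sharing
a variable with it. The events chosen in one round have disjoint variables.

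Near a given event, the first $t$ rounds coincide with those of a large finite
subsystem, and the latter form a run of the Moser--Tardos procedure. So each
event is resampled at most $1/\Delta$ times in expectation, and almost surely
every variable stabilizes. An event occurring in the limit would be chosen with
conditional probability at least $1/(\Delta+1)$ in each late round, hence
infinitely often. Thus the law $\nu$ of the limit is a $G$-invariant probability
measure, concentrated on configurations $\xi$ in which no bad event occurs.

4. \emph{The chain map.} Take a smooth function $\eta:\mathbb R\to[0,1]$ equal to
$0$ on $(-\infty,-\delta]$ and to $1$ on $[0,\infty)$. For $\xi\in[-m,m]^Y$, let
$\pi_v(x)$ be proportional to $\prod_{w\in Y}\eta(f_v(x)-f_w(x))$, with
$\sum_v\pi_v=1$. On any fixed simplex only finitely many $v$ and $w$ matter,
uniformly in $\xi$. The normalizing sum is at least one, so the $\pi_v$ are smooth
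and their derivatives are bounded uniformly in $\xi$. For a $p$-simplex $s$ define
\[
 F_\xi(s)=\sum_{v_0,\dots,v_p}\Bigl(\int_s\pi_{v_0}\,d\pi_{v_1}\cdots
 d\pi_{v_p}\Bigr)\,v_0\wedge\dots\wedge v_p .
\]
Stokes' theorem and $\sum\pi_v=1$ give $\partial F_\xi=F_\xi\partial$ and
$\varepsilon F_\xi=\varepsilon$.

Let $s$ be short, and let $\xi$ avoid the bad events. For $v\notin O_s$ we have
$f_v-f_{y_0}\le-m$ on $s$, so $\pi_v=0$ there. Since $A_s^\delta$ does not occur,
at most $p$ of the $\pi_v$ are nonzero at any point of $s$. At an interior point
$\pi_v=0$ implies $d\pi_v=0$, because $\pi_v\ge0$. Therefore $F_\xi(s)=0$. The
average $F=\int F_\xi\,d\nu(\xi)$ has all the required properties.
\end{proof}

\section{Reduction of cyclic chains to simplicial chains}

\subsection{A resolution}

Let $A$ be $\CC$ or $C^\infty(X)$. Tensor powers of $C^\infty(X)$ are completed,
while all sums over the group are finite. The Connes complex
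$C^\lambda(A\rtimes\Gamma)$ is a direct sum of subcomplexes $C^\lambda_{[g]}$,
according to the conjugacy class of the product of the group elements in a
tensor. We recall the standard description of $C^\lambda_{[g]}$
(cf.\ \cite{Bur,BN}).

Put $\tilde L_m=A^{\otimes(m+1)}\otimes\CC[\Gamma^{m+1}]$ and consider the map
\begin{equation}\label{labels}
 (a_0,\dots,a_m;y_0,\dots,y_m)\longmapsto
 T_{g^{-1}y_m}^{-1}a_0T_{y_0}\otimes T_{y_0}^{-1}a_1T_{y_1}\otimes\dots\otimes
 T_{y_{m-1}}^{-1}a_mT_{y_m}.
\end{equation}
It identifies the coinvariants of the diagonal action of $C$ with the Hochschild
chains of class $[g]$. We call the $y_i$ \emph{labels}. The $i$th face deletes
$y_i$ and acts on the $a$'s as the $g$-twisted Hochschild face. The cyclic
permutation becomes
\[
 (a;y)\mapsto(g^{-1}a_m,a_0,\dots,a_{m-1};\,g^{-1}y_m,y_0,\dots,y_{m-1}).
\]
Its $(m+1)$st power is $g^{-1}$, so the coinvariants $\tilde L_Z$ form a cyclic
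module. Let $(L,b)$ be its Connes complex. Then $L_{\bar C}=C^\lambda_{[g]}$. Each
$L_m$ is a projective $\CC\bar C$-module, being the quotient of a free module by
a commuting action of a finite group.

Let $Y=Z\backslash\Gamma$ be the Schreier graph for a finite generating set. The
group $\bar C$ acts on it freely, so $\cK$ is a projective resolution of $\CC$
over $\CC\bar C$. In particular, the map $F$ of Proposition~\ref{short} is
equivariantly homotopic to the identity.

\begin{lemma}\label{theta}
Let $\mu:L\to\cD$ be a quasi-isomorphism of nonnegatively graded complexes of
$\CC\bar C$-modules. There is an equivariant chain map
$\Theta:L\to\cK\otimes\cD$ such that
\begin{enumerate}
\item[\rm(i)] $(\varepsilon\otimes1)\Theta=\mu$;
\item[\rm(ii)] the image of a chain with labels $y_0,\dots,y_m$ involves only
faces of the simplex with vertices $Zy_0,\dots,Zy_m$;
\item[\rm(iii)] $\Theta$ induces an isomorphism
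$H_*(C^\lambda_{[g]})\simeq H_*((\cK\otimes\cD)_{\bar C})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a chain $x$ with labels $y_0,\dots,y_m$, let $\bar y\in\cK_0$ be the mean of
the cosets $Zy_i$. It is unchanged by the cyclic permutation. Define inductively
\[
 \Theta(x)=\bar y\otimes\mu(x)+\bar y\wedge\Theta(bx).
\]
The operator $\bar y\wedge$ is a homotopy between the identity of $\cK$ and
$\bar y\,\varepsilon$. Hence $\Theta$ is a chain map satisfying (i) and (ii). By (i) it is
a quasi-isomorphism between complexes of projective modules that are bounded
below. It is thus an equivariant homotopy equivalence, which gives (iii).
\end{proof}

\subsection{Elements of infinite order}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
1. Take $A=\CC$. The Hochschild complex of $\tilde L_Z$ computes the homology of
$Z\simeq\mathbb Z$, which is $\CC$ in degrees $0$ and $1$. Connes' operator from
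degree $0$ to degree $1$ takes $(y)$ to the loop $(g^{-1}y,y)$, up to sign and
degenerate terms, so it is bijective. By Connes' exact sequence the augmentation
$\mu:L\to\CC$ is a quasi-isomorphism. We apply Lemma~\ref{theta} with $\cD=\CC$.

2. Write $e=\sum e_hT_h$, and let $e(h)$ be the bounded operator $e_hT_h$. Then
$\sum_{h'h''=h}e(h')e(h'')=e(h)$, and $e(h)$ is of trace class for $h\ne1$. Since
$g\ne1$, we can define
\[
 c_m=\sum_{h_0\cdots h_m\in[g]}\Tr\bigl(e(h_0)\cdots e(h_m)\bigr)\,
 h_0\otimes\dots\otimes h_m\in C^\lambda_{[g]}.
\]
Let $m$ be even. Every face of $c_m$ equals $c_{m-1}$. This chain is cyclically
symmetric and has odd degree, so it is zero in the Connes complex. Hence $c_m$
is a cycle. The sum of the coefficients is a cyclic cocycle in even degree, and
its value on $c_m$ is $\sum_{h\in[g]}\Tr e(h)=\ind_gD$.

3. Let $\kappa$ bound the word length on the support of $e$. By \eqref{labels},
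consecutive labels in $c_m$ are at distance at most $\kappa$. So $\Theta(c_m)$ is
a combination of $m$-short simplices, and $F\Theta(c_m)=0$ for large $m$. Since
$F$ is homotopic to the identity, $c_m$ is a boundary by (iii). Therefore
$\ind_gD=0$.
\end{proof}

\section{Comparison of the analytic and topological cocycles}

In this section $g^r=1$, $A=C^\infty(X)$ and $E=\psi_r(T^*_\CC M)$. All formulas
are linear in $E$, so we treat it as a bundle.

\subsection{Cycles defined by families of symbols}

We use Quillen's calculus of cochains \cite{Qui}. Multilinear maps from $\cA$ to a
graded algebra form an algebra under concatenation. Each argument adds one to
the degree, and signs follow the Koszul rule. This algebra carries the
differential $\delta$ dual to the bar differential, and $\delta\rho=-\rho^2$ for
a homomorphism $\rho$. Let $\tau$ be a graded trace and $\phi$ a cochain with $j$
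arguments. Summing $\tau\circ\phi$ over the signed cyclic permutations gives a
cyclic cochain $\tau^\natural(\phi)$ of degree $j-1$. The map $\tau^\natural$
vanishes on graded commutators and takes $\delta$ to the cyclic differential.
Hence Chern--Weil identities such as \eqref{cs1} hold for cochains, with
$\delta$ in place of $d_B$.

A \emph{family} over a closed oriented manifold $B$ is an invertible matrix $u$
over $C^\infty(B\times X)\rtimes\Gamma$. Put
\[
 \omega=u^{-1}d_Bu,\qquad w(u)=\sum_{j\ge1}\frac1j\tr\omega^{\otimes j},\qquad
 z(u)=\int_Bw(u).
\]
Here $w(u)$ is a form on $B$ with values in $C^\lambda(\cA)$. Since
$d_B\omega=-\omega^2$, it is closed for the total differential, and $z(u)$ is a
cycle of degree $\dim B-1$. Substituting $\omega$ for all arguments of a cochain
is multiplicative and takes $\delta$ to $d_B$, and
\begin{equation}\label{subst}
 \tau^\natural(\phi)(w(u))=\tau\bigl(\phi(\omega,\dots,\omega)\bigr).
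\end{equation}

Fix $k>n$ and put $m=2k-1$. Choose a continuous linear right inverse $Q$ of the
symbol map on $\psi$DOs, and extend it to $\cA$ by $Q(aT_h)=Q(a)T_h$. The
curvature $\delta Q+Q^2$ takes values in $\Psi^{-1}$. Let $\rho:\cA\to\Omega_E$ be
the natural homomorphism. Define
\begin{align}
 \an&=\frac1{k!}\Bigl(\frac{-1}{2\pi i}\Bigr)^k
 \Tr_g^\natural\bigl((\delta Q+Q^2)^k\bigr),\notag\\
 \tp&=-\frac1{2\pi i}\int_0^1\tau_g^\natural\Bigl(\rho\exp
 \frac{-(\nabla^2+t[\nabla,\rho]+(t^2-t)\rho^2)}{2\pi i}\Bigr)_{2k}dt,
 \label{top}
\end{align}
where the subscript selects the part with $2k$ arguments. Both are continuous
cyclic $m$-cochains supported on $C^\lambda_{[g]}$. The first is a cocycle by the
Bianchi identity. The second is a component of the Chern--Simons form of the
pair $\delta+\nabla$, $\delta+\nabla+\rho$. By \eqref{cs1} its coboundary consists
of terms with $2k+1$ factors $[\nabla,\rho]$. These vanish for reasons of degree,
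so $\tp$ is a cocycle too.

\begin{lemma}\label{eval}
Let $u$ be a family with $\dim B=2k$. Choose a smooth family $U$ over $\Psi^0$
with symbol $u$, and define $e$ by \eqref{idem} with $U$ in place of $D$. Then
\begin{align}
 \an(z(u))&=\int_B\Tr_g\Bigl(e\exp\frac{-(e\nabla_Be)^2}{2\pi i}
 -e_1\exp\frac{-(e_1\nabla_Be_1)^2}{2\pi i}\Bigr),\label{evan}\\
 \tp(z(u))&=\int_B\cs_g(\nabla_0,u^{-1}\nabla_0u).\label{evtop}
\end{align}
Here $\nabla_B$ is $d_B$ plus any one-form with values in matrices over
$\Psi^0$, and $\nabla_0$ is any noncommutative connection in $E$ over
$B\times X$.
\end{lemma}

\begin{proof}
By transgression the right-hand sides do not depend on the connections. We take
$\nabla_B=d_B$ and $\nabla_0=d_B+\nabla$.

1. By \eqref{subst}, the left-hand side of \eqref{evan} is the integral of the
$k$th Chern character form of $d_B+Q\omega$. Conjugation by $V$ turns $ed_Be$ into
$d_B+a$, where $a=S_0d_BS_0+(1+S_0)R\,d_BU$. Both $a$ and $Q\omega$ have the flat
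symbol $\omega$. So their difference has order $-1$, and so do the curvatures
along the segment joining them. The transgression form has order $-k<-n$, and
Stokes' theorem gives \eqref{evan}.

2. By \eqref{subst}, $\tp(z(u))=\int_B\cs_g(\nabla_0,\nabla_0+\omega)$. We have
$u^{-1}\nabla_0u=\nabla_0+\omega+\alpha$ with $\alpha=u^{-1}[\nabla,u]$. By
\eqref{cs2} it suffices to show that
$\cs_g(\nabla_0+\omega,\nabla_0+\omega+\alpha)$ has no component of degree $2k$.
Since $d_B+\omega$ is flat, each term in the curvature of
$\nabla_0+\omega+t\alpha$ has positive degree along $X$. Its degree along $B$ is
therefore at most its degree along $X$. The total degree along $X$ is less than
$2n$, and $2n<2k$.
\end{proof}

Choose a smooth matrix projection $\beta$ over $\mathbb S^{2k}$ with
$\int\ch\beta=1$, and put $u_\sigma=\sigma\otimes\beta+1\otimes(1-\beta)$.

\begin{lemma}\label{bott}
One has $\an(z(u_\sigma))=\ind_gD$ and $\tp(z(u_\sigma))=I_g(\sigma,E)$.
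\end{lemma}

\begin{proof}
1. Let $e_D$ be the idempotent of $D$, and put $\Delta=e_D-e_1$. With the obvious
lifts, the idempotent of the family is $e=e_1+\Delta\otimes\beta$. Since
$\tr(d\beta)^{2k}=0$,
\[
 \Tr_g\bigl(e(de)^{2k}\bigr)=\Tr_g(\Delta^{2k+1})\,\tr\beta(d\beta)^{2k}.
\]
The element $\Delta^2$ commutes with $e_D$ and $e_1$, and
$\Delta^{2j+1}-\Delta^{2j+3}=[e_De_1,\Delta^{2j}[e_1,\Delta]]$. Hence
$\Tr_g\Delta^{2k+1}=\Tr_g\Delta$, and \eqref{evan} gives the first equality.

2. In \eqref{evtop} take
$\nabla_0=\nabla+\beta d_B\beta+(1-\beta)d_B(1-\beta)$. The integrand then
becomes $I_g(\sigma,E)\ch\beta$.
\end{proof}

\subsection{Geometric cycles}

Let $P\to B$ be a principal $C$-bundle, with $B$ closed and oriented of dimension
$2k$. Let $W$ be a finite-dimensional representation of $Z$, and let
$v:X_P\to GL(W)$ be smooth and $Z$-equivariant. Over $X_P^g$ the map $v$ splits
into its restrictions $v_\zeta$ to the eigenspaces of $g$. Put
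$\ch_g(v)=\sum\zeta\ch(v_\zeta)$, where $\ch(v_\zeta)$ is the class of the
Chern--Simons form of the pair $d$, $v_\zeta^{-1}\circ d\circ v_\zeta$. We use two
classical results \cite{AS}.
\begin{itemize}
\item The localization theorem: the classes $\ch_g(v)$, as $W$ and $v$ vary, span
$H^{odd}(X_P^g;\CC)$.
\item The equivariant index theorem for families (for flat bundles see also
\cite{Ben}): if $U_v$ is a family of $Z$-invariant $\psi$DOs on the fibres of
$M_P$ with symbol $v$, then
\begin{equation}\label{AS}
 \int_B\ch_g(\ind U_v)=\int_{X_P^g}\ch_g(v)\Td_g\mathcal T .
\end{equation}
\end{itemize}

Trivialize $P$ over a finite good cover $\{B_i\}$, with transition elements
$c_{ij}\in C$. Take real functions $\chi_i\in C_c^\infty(B_i)$ with
$\sum\chi_i^2=1$. Put $\Pi=|Z|^{-1}\sum_{z\in Z}z_WT_z$, where $z_W$ is the action
of $z$ on $W$. A $Z$-invariant family $a$ of symbols or operators acting in $W$
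is given by local representatives $a_i=T_{c_{ij}}a_jT_{c_{ij}}^{-1}$, which
commute with $\Pi$. The map
\[
 \iota(a)=\bigl(\chi_i\chi_j\,a_iT_{c_{ij}}\Pi\bigr)_{ij}
\]
is multiplicative, so $u=1+\iota(v-1)$ is a family for the subgroup $C$. In this
subgroup $g$ is central. Let $z(P,v)\in C^\lambda_{[g]}$ be the part of $z(u)$ in
which the product of the group elements is equal to $g$. We call $z(P,v)$ a
\emph{geometric cycle}.

\begin{lemma}\label{agree}
The cocycles $\an$ and $\tp$ coincide on geometric cycles.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{eval} to the group $C$ and its conjugacy class $\{g\}$. Over a
chart $B_0$ we have $\iota(a)=p\,a_0\Pi\,p'$, where $p$ is the column
$(\chi_iT_{c_{i0}})$ and $p'$ is the row $(\chi_jT_{c_{0j}})$. They satisfy $p'p=1$
and $p'd_Bp=0$. In particular,
\[
 \Tr_g\iota(a)=|Z|^{-1}\Tr(a_0\,g_WT_g),
\]
and similarly for $\tau_g$.

Take $U=1+\iota(U_v-1)$ and $R=1+\iota(R_v-1)$, where $R_v$ is an invariant
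parametrix of $U_v$. Then $e-e_1=\iota(e_v-e_1)$, where $e_v$ is the idempotent
\eqref{idem} of $U_v$ and $[e_v]-[e_1]$ is the index bundle. Let $\nabla_B$ be the
sum of the compressions of $d_B$ by $\iota(1)$ and by $1-\iota(1)$. The range of
$1-\iota(1)$ contributes nothing to \eqref{evan}. On the range of $\iota(1)$, the
maps $p$ and $p'$ identify $\nabla_B$ with the flat connection of $M_P$. Therefore
\[
 \an(z(P,v))=|Z|^{-1}\int_B\ch_g(\ind U_v).
\]
In \eqref{evtop} use, on the range of $\iota(1)$, the connection obtained through
$p$ and $p'$ from a $Z$-invariant connection in $\psi_r(\mathcal T)$ over $X_P$.
On the complementary range $u=1$, and we use any connection. This gives
\[
 \tp(z(P,v))=|Z|^{-1}\int_{X_P^g}\ch_g(v)\,\ch_g\psi_r(\mathcal T).
\]
The two numbers are equal by Lemma~\ref{todd} and \eqref{AS}.
\end{proof}

\subsection{Reduction to geometric cycles}

Let $\cD^j$ be the de Rham complex of $X^g$ modulo forms of degree greater than
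$j$, with $i$-forms placed in homological degree $2j-i$. Put
$\cD=\bigoplus_{j\ge0}\cD^j$. Forgetting the labels and restricting to $X^g$ gives
an equivariant chain map $\res:L\to C^\lambda(C^\infty(X^g))$. Let now $\rho$ be
the inclusion of $C^\infty(X^g)$ in $\Lambda(X^g)$, and define
\[
 \mu_j=\frac1{j!}\Bigl(\frac{-1}{2\pi i}\Bigr)^{j+1}\int_0^1
 \bigl(\rho\,(t\,d\rho+(t^2-t)\rho^2)^j\bigr)^\natural dt:\
 C^\lambda(C^\infty(X^g))\longrightarrow\cD^j .
\]
By transgression, $(\delta+d)\mu_j$ is a multiple of $((d\rho)^{j+1})^\natural$,
which is zero in $\cD^j$. So $\mu_j$ is a chain map. Put
$\mu=(\bigoplus\mu_j)\circ\res$.

\begin{lemma}\label{mu}
{\rm(i)} Let $v$ be an invertible matrix function on $B\times X^g$, or on $X_P^g$.
Then $\mu_j(w(v))$ is cohomologous, as a form on $B$ with values in $\cD^j$, to
the component $\ch(v)_{2j+1}$ of degree $2j+1$.

{\rm(ii)} The map $\mu:L\to\cD$ is a quasi-isomorphism.
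\end{lemma}

\begin{proof}
(i) By \eqref{subst}, $\mu_j(w(v))$ is the component of degree $2j+1$ of the
Chern--Simons form of the pair $d_B+d$, $d_B+d+\omega$. As in step 2 of
Lemma~\ref{eval}, it differs from $\ch(v)_{2j+1}$ by an exact form and by terms
containing $v^{-1}dv$ and $j$ curvature factors. These terms have degree at least
$j+1$ along $X^g$.

(ii) The simplicial set of labels is contractible. By the Eilenberg--Zilber
theorem, the homology of $\tilde L$ is the $g$-twisted Hochschild homology of
$C^\infty(X)$. The twisted Hochschild--Kostant--Rosenberg theorem \cite{BN} says
that for $g$ of finite order, restriction to $X^g$ identifies this homology with
$HH_*(C^\infty(X^g))=\Lambda(X^g)$. Taking coinvariants of the finite group $Z$ is
exact. So $\res$ is an isomorphism on Hochschild homology, and hence on cyclic
homology.

Next, for every $l\ge0$,
\[
 H_l(\cD)=\Lambda^l(X^g)/d\Lambda^{l-1}(X^g)\oplus H^{l-2}(X^g)\oplus
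 H^{l-4}(X^g)\oplus\cdots .
\]
The map from $HC_l(C^\infty(X^g))$ to the first summand is induced by $\mu_l$ and
is a nonzero multiple of $a_0\,da_1\cdots da_l$. By Connes' theorem \cite{Con} it
is onto, and its kernel is isomorphic to the sum of the other summands, which is
finite-dimensional. The classes $\ch(v)$ span
$H^{odd}(\mathbb S^{l+1}\times X^g)$. So by (i), linear combinations of the cycles
$z(v)$ over $\mathbb S^{l+1}$ give every element of $H_l(\cD)$ with zero first
component. Thus the kernel maps onto a space of the same finite dimension, and
the map on homology is bijective.
\end{proof}

\begin{proposition}\label{span}
For large $k$, the $[g]$-component of $z(u_\sigma)$ is homologous to a linear
combination of geometric cycles.
\end{proposition}

\begin{proof}
By Lemmas~\ref{theta} and \ref{mu}, the map $\Theta$ identifies
$H_m(C^\lambda_{[g]})$ with the direct sum of the spaces
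$\mathcal H^j=H_m((\cK\otimes\cD^j)_{\bar C})$.

1. \emph{The components of $z(u_\sigma)$ with $j<2n$ vanish.} We have
\[
 u_\sigma^{-1}d_Bu_\sigma=(1-\sigma^{-1})\otimes\beta\,d\beta
 +(\sigma-1)\otimes(1-\beta)\,d\beta .
\]
So consecutive labels in $z(u_\sigma)$ are at distance at most some $\kappa$
independent of $k$. For $j<2n$ the complex $\cD^j$ lies in degrees less than $4n$.
Hence the $j$th component of $\Theta(z(u_\sigma))$ involves only simplices of
dimension between $m-4n$ and $m$. For large $m$ they are $m$-short, by
Lemma~\ref{theta}(ii) and the triangle inequality. This component is therefore
annihilated by $F\otimes1$, which is equivariantly homotopic to the identity.

It remains to show that the classes of geometric cycles span a space containing
$\mathcal H^j$ for each $j\ge2n$.

2. \emph{The class of a geometric cycle.} Let $u=1+\iota(v-1)$. The $g$-component
of $w(u)$ lifts to a closed $C$-equivariant form $\tilde w$ on $P$ with values in
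$L$. Over a chart $B_0$ the lift is defined by \eqref{labels}, with the label
attached to the matrix index $i$ taken in the coset $c_{0i}Z$.

Conjugation by ${\rm diag}(T_{c_{0i}})$ turns $u$ into
$1+(\chi_i\chi_j)\otimes(v_0-1)\Pi$. This is a matrix over $C^\infty(X)\rtimes Z$,
and $Z$ acts trivially on $X^g$. Extracting the coefficient of $g$ by means of the
characters of $Z$, we obtain
\[
 \res\tilde w=|Z|^{-1}\sum_\zeta\zeta\,
 w\bigl(1+(\chi_i\chi_j)\otimes(v_\zeta-1)\bigr).
\]
The matrix $(\chi_i\chi_j)$ is the projection onto a trivial line bundle. By
Lemma~\ref{mu}(i), the $j$th component of $\mu(\tilde w)$ is cohomologous to
$|Z|^{-1}\ch_g(v)_{2j+1}$.

Choose a locally finite equivariant partition of unity $(\pi_y)_{y\in Y}$ on $P$.
With signs given by the Koszul rule,
\[
 \gamma=\sum_p\sum_{y_0,\dots,y_p}\pm\,\pi_{y_0}d\pi_{y_1}\cdots d\pi_{y_p}\;
 y_0\wedge\dots\wedge y_p
\]
is a closed equivariant form with values in $\cK$, and $\varepsilon\gamma=1$.
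Consider equivariant forms on $P$ with values in $\cK\otimes\cD$. The kernel of
$\varepsilon\otimes1$ is acyclic, because on it the graded commutator of the total
differential with $(\sum\pi_yy)\wedge$ is the identity plus a nilpotent operator.
Hence $\Theta(\tilde w)$ is cohomologous to $\gamma\wedge\mu(\tilde w)$. The map
$\Theta$ is built from $\mu$ and the face maps, so it commutes with integration
over $B$. Thus the $j$th component of $\Theta(z(P,v))$ is the class of
\begin{equation}\label{push}
 |Z|^{-1}\int_B\gamma\wedge\ch_g(v)_{2j+1}.
\end{equation}

3. \emph{Spanning.} Let $j\ge2n$, so that $\cD^j$ is the whole de Rham complex.
Let $X_d$ be the union of the $d$-dimensional components of $X^g$. Equivariant
cochains $\cK\to\Lambda(X_d)$ compute the cohomology of $X_d\times_CEC$, and
evaluation on $\gamma$ is the \v Cech--de Rham formula for the pull-back to
$(X_d)_P$. By Poincar\'e duality on $X_d$ we get
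\[
 \mathcal H^j=\bigoplus_dH_{m-2j+d}(X_d\times_CEC;\CC).
\]
Under this identification the map $a\mapsto\int_B\gamma\wedge a$ is, up to sign,
Poincar\'e duality on $(X_d)_P$ followed by the natural map to $X_d\times_CEC$.

Put $l=m-2j+d$. Then $l<2k$. By Thom's theorem, $H_l(X_d\times_CEC;\CC)$ is
spanned by images of fundamental classes of closed oriented $l$-manifolds $B'$.
Given such a map of $B'$, take $B=B'\times\mathbb S^{2k-l}$, and let $P$ be induced
by the composition $B\to B'\to BC$. The map of $B'$ lifts to $(X_d)_P$. The
Poincar\'e dual $a$ of the lifted class has degree $2k+d-l=2j+1$. Extend $a$ by
zero to the other components of $X_P^g$. By the localization theorem, $a$ is a
linear combination of classes $\ch_g(v)$. By \eqref{push}, the same combination
of the cycles $\pm|Z|\,z(P,v)$ has the prescribed component in $\mathcal H^j$, and
all its other components are zero.
\end{proof}

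\begin{proof}[Proof of Theorem~\ref{main}(b)]
For large $k$, Proposition~\ref{span} and Lemma~\ref{agree} give
$\an(z(u_\sigma))=\tp(z(u_\sigma))$. By Lemma~\ref{bott} this is the required
equality.
\end{proof}

\section{Index formula in cyclic cohomology}

For $g$ of finite order $r$ and any $k>n$, let ${\rm Todd}_g(T^*_\CC M)$ be the
cyclic cocycle \eqref{top} with $E=\psi_r(T^*_\CC M)$. The formula for
$u_\sigma^{-1}d_Bu_\sigma$ above shows that $z(u_\sigma)$ is a universal nonzero
multiple of $\tr\bigl((\sigma^{-1}-1)\otimes(\sigma-1)\bigr)^{\otimes k}$. So
$\langle[\sigma],\varphi\rangle=\varphi(z(u_\sigma))$ is a normalization of Connes'
pairing of $K_1(\cA)$ with $HC^{2k-1}(\cA)$. Theorem~\ref{main} and
Lemma~\ref{bott} give the statement announced in the introduction.

\begin{theorem}
For every discrete group, every smooth action on a closed manifold and every
elliptic operator $D$,
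\[
 \ind D=\sum_{[g]\text{\rm\ of finite order}}
 \langle[\sigma(D)],{\rm Todd}_g(T^*_\CC M)\rangle .
\]
\end{theorem}

\section{Examples. Remarks}

\subsection{Example. Affine transformations of a torus}

Let $\Gamma$ be any subgroup of $\mathbb T^n\rtimes GL_n(\mathbb Z)$, acting on
$M=\mathbb T^n$. The flat connection is invariant, so the twisting bundle enters
\eqref{Ig} only through the trace of $h$. We obtain
\[
 \ind D=-\sum_h\frac{(d_h-1)!}{(2\pi i)^{d_h}(2d_h-1)!\,\det(1-h|_{\mathcal N_h})}
 \int_{S^*M^h}\tr\bigl((\sigma^{-1}d\sigma)^{2d_h-1}\bigr)_h .
\]
The sum is over the elements of finite order with $d_h=\dim M^h\ge1$. Here
$\mathcal N_h$ is the normal bundle of $M^h$, and the subscript $h$ denotes the
coefficient of $T_h$.

\subsection{Remark. The vanishing statement}

Let $\Gamma$ act trivially on $\mathbb S^1$, let $U$ be a scalar $\psi$DO of index
one, and let $p$ be an idempotent matrix over $\CC\Gamma$. For $D=1+(U-1)p$, the
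number $\ind_gD$ is the Hattori--Stallings trace of $p$ at $g$. So
Theorem~\ref{main}(a) contains the Bass conjecture proved in \cite{OA}, and any
proof of it must be at least as strong.

The proof of (a) uses only that the operators $e(h)$, $h\ne1$, are of trace class.
It therefore applies to groups of quantized canonical transformations as well,
and shows that the vanishing proved in \cite{SSch} for special groups holds for
all groups. We do not compute the terms of finite order in that setting.

\subsection{Remark. Invertibility in the $C^*$-crossed product}

The operator \eqref{op} is already Fredholm if its symbol is invertible in the
maximal crossed product $C(X)\rtimes_{\max}\Gamma$. One would like
\eqref{formula} to hold in this generality whenever its right-hand side makes
sense. This is false. The obstruction is the Kazhdan projection, as is familiar
from the Baum--Connes conjecture.

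\begin{proposition}\label{counter}
There are a torsion-free group of isometries of $M=\mathbb S^4\times\mathbb S^1$
and an operator \eqref{op} whose symbol is invertible in the maximal (hence also
in the reduced) crossed product, for which the right-hand side of
\eqref{formula} is defined and differs from the index.
\end{proposition}

\begin{proof}
The group $SO(5)$ has a dense, finitely generated subgroup $\Gamma$ with property
(T) \cite{Mar}. By Selberg's lemma we may take it torsion-free. Let $SO(5)$ act on
the first factor of $M$.

Consider the product of the symbol of the Euler operator on $\mathbb S^4$ and a
scalar symbol of index one on $\mathbb S^1$. This class in $K_{SO(5)}(T^*M)$
restricts to zero on $M$. So it is defined by an equivariant map $u:X\to GL(W)$,
for some unitary representation $W$. An invariant $\psi$DO $U$ with symbol $u$ has
equivariant index equal to twice the trivial representation.

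Let $a$ be the mean of the operators $h_WT_h$ over a finite symmetric generating
set containing $1$. Put $D_l=1+(U-1)a^l$. By property (T), $a^l$ converges in the
maximal norm to the Kazhdan projection $p$, which commutes with $u$. Thus
$\sigma(D_l)$ tends to the invertible element $1+(u-1)p$. On $L^2$, the operators
$D_l$ converge in norm to the sum of $U$ on the $SO(5)$-invariant sections and the
identity on their complement. Hence for large $l$ the symbol is invertible and
$\ind D_l=2$.

Since $\Gamma$ is not amenable, $a^l\to0$ in the reduced norm. So
$\sigma(D_l)\to1$ and $d\sigma(D_l)\to0$ in that norm. For an invariant connection,
\eqref{Ig} is a finite sum of integrals of fixed forms against the coefficients
at $T_1$ of odd powers of $\sigma^{-1}d\sigma$. These coefficients are continuous
in the reduced norm. Therefore the right-hand side of \eqref{formula} is defined
for large $l$, and it tends to zero.
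\end{proof}

We do not treat the intermediate case of symbols invertible in
$\ell^1(\Gamma,C(X))$. For a nonisometric action the inverse symbol then need
not be differentiable, so a formula of a different shape would be needed.

\end{document}
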